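\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand\Rs{{\mathbb R}}
\newcommand\dd{\partial}
\newcommand\jr{\langle r\rangle}
\newcommand\hs{\hat\sigma}
\newcommand\cL{{\mathcal L}}
\newcommand\cH{{\mathcal H}}
\newcommand\cN{{\mathcal N}}
\newcommand\cR{{\mathcal R}}
\newcommand\cT{{\mathcal T}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cF{{\mathcal F}}
\newcommand\cI{{\mathcal I}}
\newcommand\cV{{\mathcal V}}
\newcommand\vt{\vartheta}
\DeclareMathOperator\ddiv{div}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\Lie{Lie}

\begin{document}

\title{A steady Euler flow with knotted compact support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth steady Euler flows in $\Rs^3$ whose support is a solid torus and which have no continuous symmetry. The support may be knotted as the $(n,N)$ torus knot, for every $n$ and all large $N$ coprime to $n$, and may be placed in any neighbourhood of a circle.
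\end{abstract}

\maketitle

\section{Introduction}

We study the steady Euler equation in $\Rs^3$,
$$(u\cdot\nabla)u=-\nabla p,\qquad \ddiv u=0.$$
Gavrilov \cite{G} found a nonzero solution $u\in C_0^\infty(\Rs^3)$ supported near a circle; see also \cite{CLV}. His flow is axisymmetric, and it is localizable, that is, $u\cdot\nabla p=0$. Under analyticity and some boundary hypotheses, the second property forces the first \cite{PS}. Enciso and Fern\'andez \cite{EF} have constructed smooth compactly supported flows which are not localizable, but these are again axisymmetric. To our knowledge so are all the known smooth examples, apart from sums of such flows whose supports do not overlap. With less regularity, there are piecewise smooth flows supported near a circle \cite{DEP} or a helix \cite{PW}, and weak solutions \cite{CS}.

In bounded domains, smooth flows with nested invariant tori and no continuous symmetry are now known \cite{GLT,La}. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP} obtained them in solid tori of any knot type. These flows do not vanish on the boundary. We show that both the lack of symmetry and knotting are compatible with compact support.

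\begin{theorem}
For every integer $n\ge1$ there are constants $N_0$ and $C$ such that, for each $N\ge N_0$ coprime to $n$, there is a steady Euler flow $(u,p)\in C_0^\infty(\Rs^3)$ with the following properties.
\begin{enumerate}
\item[(i)] The support of $u$ is a smoothly embedded solid torus whose core is the $(n,N)$ torus knot, and $u$ has no zeros in its interior.
\item[(ii)] The support lies within distance $C/N$ of the unit circle.
\item[(iii)] The Bernoulli function $p+\frac12|u|^2$ attains its maximum exactly on the core. Its other level sets inside the support are tori, and every streamline on such a torus is dense in it.
\item[(iv)] Only finitely many isometries of $\Rs^3$ preserve $u$, even when $n=1$.
\end{enumerate}
\end{theorem}

We first find a flow in a helical tube which transmits no force along the tube, the radius of the helix being larger than that of the tube. Then we bend the axis of the helix into a large circle. We do not obtain all knot types; this is discussed in the last section.

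Several ideas come from earlier work. In \cite{EPP} a field with constant rotation number is transported by an unknown immersion, the normal displacement is kept as a separate unknown so that a favourable sign removes the small divisors, and Hamilton's theorem with quadratic error is applied. We use the same scheme; a related one appears in \cite{BW}. Our quadratic form is a version of the hydromagnetic energy principle \cite{BFKK}, and its reduction for a cylinder is due to Newcomb \cite{N}. The condition of zero force corresponds to the solvability conditions in \cite{DEP,EF}. The main new steps are the estimates at a boundary where the flow vanishes to infinite order (Lemma \ref{reg}) and the construction of the helical tubes.

\section{Auxiliary differential equations}

\subsection{A system on the solid torus}

Let $M=\{y\in\Rs^2:|y|\le R\}\times\Rs/L\mathbb Z$, with cylindrical coordinates $r,\theta,z$. Put $s=r^2/2$, $S=R^2/2$ and $\jr=\sqrt{1+r^2}$. A prime means $\dd_s$. For a constant $\iota$ let
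$$\Theta=\dd_\theta,\quad D=\dd_z+\iota\Theta,\quad \alpha=d\theta-\iota\,dz,\quad \Omega=ds\wedge d\theta\wedge dz,\quad \beta=i_D\Omega=ds\wedge\alpha .$$
Functions on $M$ are integrated against $\Omega$. The average in $\theta$ is denoted by $P$, and the average in $\theta$ and $z$ by a bar. On functions with zero average, $\Theta^{-1}$ and $\dd_z^{-1}$ are convolutions with bounded kernels on the circle, so they are bounded in every $C^k$.

Let $F(s)$ be a positive function on $[0,S)$ such that $\sigma=-2F/F'$ is the product of $(S-s)^3$ and a smooth positive function on $[0,S]$. Then $\sqrt F$ vanishes to infinite order at $s=S$. Given a metric $g$ on $M$ with volume form $J\Omega$, a function $q$ on $M$ and a function $b(s)$, put
$$v=D/J,\qquad E_1=i_D\,dv^\flat-Jq\,ds,\qquad E_2=|v|^2+\sigma q-b .$$

\begin{lemma}\label{euler}
Let $u=\sqrt F\,v$, $\cB=\int_s^S bF/\sigma\,ds$ and $p=\cB-\frac12|u|^2$. Then, in the metric $g$,
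$$\ddiv u=0,\qquad (\nabla_uu+\nabla p)^\flat=F\left(E_1/J+E_2\,ds/\sigma\right).$$
\end{lemma}

\begin{proof}
The form $i_u(J\Omega)=\sqrt F\beta$ is closed. The left side of the second identity is $i_udu^\flat+d\cB$, and $i_udu^\flat=F(i_vdv^\flat+|v|^2ds/\sigma)$.
\end{proof}

Thus a solution of $E_1=0$, $E_2=0$ which is smooth on the closed solid torus gives an Euler flow vanishing to infinite order on the boundary. No boundary condition is needed.

\subsection{The linearized system}

From now on $g$, $q$ and all variations are \emph{symmetric}, that is, invariant under $(\theta,z)\mapsto(-\theta,-z)$. Define
$$\lambda_0=dv^\flat(\dd_{y_1},\dd_{y_2}),\qquad h=\overline{Jq},\qquad \ell=-\Theta^{-1}(1-P)\lambda_0+\dd_z^{-1}\big(P(Jq)-h\big),$$
$$\lambda=\overline{\lambda_0}+\frac{r^2h}{\jr^2},\qquad Z=d\ell+h\Big(dz+\frac{r^2\alpha}{\jr^2}\Big),\qquad V=\sigma'q-b'-2Z(v).$$
All of these are smooth on $M$, and $h,\lambda$ depend only on $s$. With a smooth horizontal field $\xi=\eta\,\dd_s+\chi\Theta$, so that $\eta=y\cdot\xi$, we associate
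$$a=-i_\xi\beta=\chi\,ds-\eta\alpha,\quad B=[D,\xi]-(\ddiv\xi)D,\quad Q=B/J,\quad \vt=Q^\flat-\eta Z .$$
Here $\ddiv\xi=\eta'+\Theta\chi$, and $da=i_B\Omega$. Let $\cL(\xi,\dot q)=(\cL_1,\cL_2)$, where
$$\cL_1=i_D(d\vt-\lambda\,da)+\big(Z(B)-h'\eta-J\dot q\big)ds,\qquad \cL_2=2\vt(v)-V\eta+\sigma\dot q .$$

\begin{lemma}\label{lin}
Under the variation $\delta g=\Lie_\xi g$, $\delta q=\xi q+\dot q$ we have $\delta E_2=\cL_2+\xi E_2$, and $\delta E_1-\cL_1$ is a smooth tame expression bilinear in $E_1$ and $\xi$.
\end{lemma}

\begin{proof}
Write $\equiv$ for equality up to terms linear in $E_1$. We have $dv^\flat=\lambda_0\beta+dz\wedge(Jq\,ds+E_1)$. This form is closed, so $D\lambda_0+\Theta(Jq)\equiv0$. Hence $\lambda_0\equiv\overline{\lambda_0}-\Theta\ell$ and $Jq\equiv h+D\ell$, that is,
$$dv^\flat\equiv\lambda\beta+Z\wedge ds,\qquad q\equiv Z(v).$$
The expressions $E_1/J$ and $E_2$ are natural in $(g,\beta,s,q)$. Up to their Lie derivatives along $\xi$, we may therefore keep $g$ fixed and vary $(\beta,s,q)$ by $(da,-\eta,\dot q)$. Then $v$ varies by $Q$. For $E_2$ this gives $\cL_2$, and for $E_1/J$ it gives
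$$i_vdQ^\flat+i_Qdv^\flat+q\,d\eta-\dot q\,ds\equiv i_v(dQ^\flat-\lambda\,da)+(Z(Q)-\dot q)ds-(v\eta)Z+Z(v)d\eta .$$
As $i_DdZ=-h'ds$, the last two terms add up to $-i_vd(\eta Z)-h'\eta\,ds/J$.
\end{proof}

A tilde will mark the objects associated with a test field $\tilde\xi$. For any $1$-form $\vt$ and any $\zeta(s)$ vanishing at $S$, Stokes' formula gives
\begin{equation}\label{ibp}
-\int\zeta\,d\vt(D,\tilde\xi)=\int\zeta\,d\vt\wedge\tilde a=\int\big(\zeta\,\vt(\tilde B)-\zeta'\vt(D)\tilde\eta\big).
\end{equation}
For a pair $G=(G_1,G_2)$, consisting of a $1$-form with $G_1(D)=0$ and a function, put $\langle G,\tilde\xi\rangle=-\int F\big(G_1(\tilde\xi)+JG_2\tilde\eta/\sigma\big)$. By \eqref{ibp}, $\langle\cL(\xi,\dot q),\tilde\xi\rangle$ does not depend on $\dot q$ and equals
\begin{equation}\label{W}
W(\xi,\tilde\xi)=\int FJ\Big[g(Q,\tilde Q)-\eta Z(\tilde Q)-\tilde\eta Z(Q)+\Big(\frac{h'}J+\frac V\sigma\Big)\eta\tilde\eta\Big]-\int F\lambda\,da\wedge\tilde a .
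\end{equation}
Since $ds(B)=D\eta$ and $\alpha(B)=D\chi$, for any $\lambda(s)$ we have
\begin{equation}\label{hel}
-\int F\lambda\,da\wedge\tilde a=\int F\lambda\big(\eta\,\alpha(\tilde B)+\tilde\eta\,\alpha(B)\big).
\end{equation}
Away from the axis, the substitution of $(Z-\lambda\alpha,0)$ for $(Z,\lambda)$ does not change $\cL$, and by \eqref{hel} it does not change $W$.

Let $\cH$ be the closure, in the norm $\big(\int F(|B|^2+\eta^2/\sigma)\big)^{1/2}$, of the pairs $U=(B,\eta)$ coming from smooth symmetric fields $\xi$. Fields vanishing near $\dd M$ give a dense subset. We will assume that
\begin{equation}\label{pos}
V+\sigma\big(h'/J-|Z|^2\big)>0\quad\text{on }M .
\end{equation}

\begin{lemma}\label{reg}
Under \eqref{pos}, $W$ is the sum of a coercive form and a compact form on $\cH$. For smooth symmetric $G$ the functional $\langle G,\cdot\rangle$ is bounded on $\cH$. Every $U\in\cH$ with $W(U,\cdot)=\langle G,\cdot\rangle$ comes from a unique solution $(\xi,\dot q)\in C^\infty(M)$ of $\cL(\xi,\dot q)=G$, and in $C^k$ norms
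$$\|(\xi,\dot q)\|_k\le C_k\Big(\|G\|_{k+k_0}+\|(g,q,b)\|_{k+k_0}\big(\|G\|_{k_0}+\|U\|_{\cH}\big)\Big).$$
Here $k_0$ is an absolute constant. The $C_k$ are uniform for $(g,q,b)$ in a $C^{k_0}$ neighbourhood independent of $k$, and for $\sigma$ in a small compact smooth family.
\end{lemma}

\begin{proof}
\emph{The form.} The first integral in \eqref{W} is coercive by \eqref{pos}. Split the second one by a radial cutoff. By \eqref{hel} the part near the boundary has norm $O(\sup\sqrt\sigma)$, which is as small as we please. On a smaller concentric solid torus $M'$ every closed $2$-form is exact, and Hodge theory gives a form $a^\circ$, linear in $B$, with $da^\circ=i_B\Omega$ and $\|a^\circ\|_{H^k}\le C\|B\|_{H^{k-1}}$. Formula \eqref{ibp} with $\vt=a^\circ$ shows that the remaining part is compact.

\emph{The data and the unknowns.} The function $f=G_1(\Theta)$ is odd and vanishes on the axis. So the form
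$$\vt_0=-\big(\Theta^{-1}(1-P)f\big)dz+\big(\dd_z^{-1}Pf\big)d\theta$$
is smooth, and $d\vt_0(D,\Theta)=f$. A smooth $1$-form annihilating $D$ and $\Theta$ is a smooth multiple of $ds$, with the loss of one derivative. Hence $G_1=i_Dd\vt_0+f_0\,ds$, and $\langle G,\cdot\rangle$ is bounded by \eqref{ibp}.

The formulas $\Lie_\Theta a=i_\Theta da-d\eta$ and $\Lie_Da=i_Dda$ determine $\xi$ from $U$, by integration in $\theta$ and $z$, up to a field invariant in $\theta$ and $z$. By symmetry that field is radial, so it is determined by its divergence. Thus each $U\in\cH$ comes from a distribution $\xi$, which has at most one derivative less than $U$. By symmetry the weak equation holds for all test fields, symmetric or not. Where $U$ is smooth, it implies that $\cL_1(\xi,0)-G_1$ annihilates $D$ and $\Theta$. This defines a smooth $\dot q$ with $\cL_1=G_1$, and then $\cL_2=G_2$. It remains to estimate $U$.

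We will use the following identity. If a $1$-form $\vt$ is closed on a torus $T=\{s=\text{const}\}$ and $\dd$ is one of $\dd_s,\Theta,\dd_z$, then
\begin{equation}\label{free}
\int_T\vt(D)\,\dd\eta\;d\theta\,dz=\int_T\vt\wedge\Lie_\dd a=\int_T\vt\wedge i_\dd i_B\Omega .
\end{equation}

\emph{Interior estimates.} Take the components of $B$ in the frame $\dd_{y_1},\dd_{y_2},D$. Let $k\ge1$ and $U\in H^{k-1}(M')$. By \eqref{ibp}, for test fields supported in $M'$ the weak equation reads
$$\int\big(\vt^*(\tilde B)+f^*\tilde\eta\big)=0,\qquad U^*=(\vt^*,f^*)=\mathsf AU+\mathsf r .$$
Here $\mathsf A$ is the positive definite matrix of the first integral in \eqref{W}, and $\mathsf r\in H^k(M')$ is linear in $a^\circ,\vt_0,f_0,G_2$. The test fields $\tilde\chi\Theta$ show that $\vt^*$ is closed on the tori.

Suppose first that $U$ is smooth. The flat Laplacian $\Delta$ in $(y,z)$ commutes with $[D,\cdot\,]$ and $\ddiv$, and $y\cdot\Delta^k\xi=\Delta^k\eta-2k\Delta^{k-1}\ddiv\xi$. For $\tilde\xi=\zeta^2\Delta^k\xi$, with a cutoff $\zeta(s)$, we therefore have
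$$(\tilde B,\tilde\eta)=\zeta^2\Delta^kU-\big(2\zeta\zeta'(\Delta^k\eta)D,\,0\big)+(\text{derivatives of $U$ of order }2k-2).$$
The middle term is supported away from the axis. Write $\Delta^k$ there in the coordinates $s,\theta,z$. Then \eqref{free} replaces $2k$ derivatives of $\eta$ by $2k-1$ derivatives of $B$, so this term contributes at most $C\|U^*\|_{H^{k-1}}(\|\zeta\nabla^kU\|_{L^2}+\|U\|_{H^{k-1}})$. Integrating by parts in the other terms and using the positivity of $\mathsf A$, we get
\begin{equation}\label{int}
\|\zeta\nabla^kU\|_{L^2}\le C\Big(\|\mathsf r\|_{H^k(M')}+\sum_{j<k}\|\mathsf A\|_{k-j}\|U\|_{H^j(M')}\Big).
\end{equation}
In general, convolve $\xi$ with a radial mollifier $j_\epsilon$ in $\Rs^3$. We have $yj_\epsilon=\epsilon^2\nabla_y\tilde\jmath_\epsilon$ with a kernel $\tilde\jmath_\epsilon$ of the same type. So $U$ is replaced by
$$U_\epsilon=j_\epsilon*U+(0,\epsilon^2\tilde\jmath_\epsilon*\ddiv\xi).$$
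Applying the adjoint of this operator to $U^*$ preserves the weak equation. By Friedrichs' lemma the result is $\mathsf AU_\epsilon+\mathsf r_\epsilon$, with $\mathsf r_\epsilon$ locally bounded in $H^k$. Now \eqref{int} gives $U\in H^k_{\rm loc}$. By induction $U$ is smooth in the interior.

\emph{Boundary estimates.} In a collar of $\dd M$, absorb $\lambda$ into $Z$, write $\vt$ for $\vt-\vt_0$, and eliminate $\dot q$. Then $\vt$ is closed on the tori and
$$2\vt(D)+\sigma\,d\vt(D,\dd_s)=JV\eta-\sigma\big(Z(B)-h'\eta\big)+JG_2-2\vt_0(D)+\sigma f_0 .$$
We prove by induction on $k\ge0$ that $\eta\in H^k$, $\sqrt\sigma\,\nabla^kB\in L^2$ and, if $k\ge1$, $B\in H^{k-1}$, up to the boundary. Let a subscript $\nu$ denote a derivative in $s,\theta,z$. The form $\vt_\nu$ is closed on the tori, and
\begin{equation}\label{diff}
\vt_\nu=B_\nu^\flat/J+\mathsf r_\nu,\qquad 2\vt_\nu(D)+\sigma\,d\vt_\nu(D,\dd_s)=JV\eta_\nu+\mathsf g_\nu ,
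\end{equation}
which defines $\mathsf r_\nu$ and $\mathsf g_\nu$. Closedness gives
\begin{equation}\label{tor}
\int_T\vt_\nu(B_\nu)=\int_T\big(\vt_\nu(\dd_s)D\eta_\nu-\vt_\nu(D)\eta_\nu'\big).
\end{equation}
For the rest of the proof, $\|\cdot\|$ is the $L^2$ norm on the torus $T$ and sums are over $|\nu|=k$. Put
$$\cN(s)=\sum\big(\|\eta_\nu\|^2+\sigma\|B_\nu\|^2\big),\qquad \Pi(s)=\sum\int_T\vt_\nu(D)\eta_\nu .$$
Call a term \emph{lower} if it contains only the data, or at most $k-1$ derivatives of $\eta$, or at most $k-2$ derivatives of $B$. Let $\cR(s)$ be a large multiple of the sum of the squared norms of the lower terms occurring in \eqref{diff} for $|\nu|\le k$. By induction $\cR$ is integrable.

Identity \eqref{tor} at order $k-1$ gives $\|\nabla^{k-1}B\|^2\le C(\cN+\cR)$. The terms of $\mathsf g_\nu$ which are not lower are bounded by $|\sigma'|\,|\nabla^kU|+|\sigma''|\,|\nabla^{k-1}B|$, up to a constant. As $s\to S$ we have $\sigma'=o(\sqrt\sigma)$ and $\sigma''=o(1)$. Hence, for $|\nu|=k$,
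$$\|\mathsf r_\nu\|^2\le C\cN+\cR,\quad \|\mathsf g_\nu\|^2\le o(1)\cN+\cR,\quad \sigma\|\vt_\nu\|^2+\sqrt\sigma\,|\Pi|\le C(\cN+\cR).$$
Multiply the second equation of \eqref{diff} by $\eta_\nu$ and use \eqref{tor}. Since $V>0$ on $\dd M$, in a thin collar we get, with some $c_0>0$ and after enlarging $\cR$,
\begin{equation}\label{Pi}
2\Pi-\sigma\Pi'=\sum\int_T\big(JV\eta_\nu^2+\sigma\vt_\nu(B_\nu)+\mathsf g_\nu\eta_\nu\big)\ge c_0\cN-\cR .
\end{equation}

We claim that $\Upsilon=-F\Pi-2\int_s^SF\cR/\sigma\,ds$ is nonpositive. By \eqref{Pi}, $\Upsilon'\ge F(c_0\cN+\cR)/\sigma$. If $\Upsilon$ is positive somewhere, then from there on
$$0<\Upsilon\le F|\Pi|\le C\sqrt\sigma\,\Upsilon',$$
so $\Upsilon$ grows faster than any power of $(S-s)^{-1}$. For $k=0$ this is impossible, because $F\Pi$ is integrable when $U\in\cH$. For $k\ge1$, identity \eqref{free} gives $\Upsilon^2\le F^2\Pi^2\le CF\|\nabla^{k-1}B\|^2\,\Upsilon'$. The function $F\|\nabla^{k-1}B\|^2$ is integrable by induction. By the Cauchy--Schwarz inequality $1/\Upsilon\ge\int_s^S\Upsilon'/\Upsilon^2\ge(S-s)^2/C$, again a contradiction. The claim follows. Since $F/\sigma$ decreases near $S$, it implies
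\begin{equation}\label{low}
\sigma\Pi\ge-2\int_s^S\cR\,ds .
\end{equation}

Give the $1$-forms on $T$ the squared norm $\int_T|\nabla s|\,a\wedge{*a}$, using the metric induced by $g$. Let $\hat a_\nu$ be the component of $a_\nu|_T=-\eta_\nu\alpha$ orthogonal to the exact forms, and let $H(s)$ be the sum of the squared norms of the $\hat a_\nu$. Then $0\le H\le C\cN$. To differentiate $H$, identify the tori by the flow of $w=\nabla s/|\nabla s|^2$. Up to an exact form, $\Lie_wa_\nu$ restricts to $i_wda_\nu=-|\nabla s|^{-1}{*B_\nu^\flat}/J$. The variation of the norm contributes $O(H)$. Since $\vt_\nu$ is closed on $T$,
$$H'=2\sum\int_T\hat a_\nu\wedge(\vt_\nu-\mathsf r_\nu)+O(H)\le-2\Pi+\tfrac14c_0\cN+C_1H+\cR .$$
Combine this with \eqref{Pi}, and note that $(|\sigma'|+C_1\sigma)|\Pi|\le o(1)(\cN+\cR)$. In a thinner collar we obtain
$$(H+\sigma\Pi)'\le C_1(H+\sigma\Pi)-\tfrac12c_0\cN+3\cR .$$
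Multiply by $e^{-C_1s}$ and integrate from $s_0$ to $S$. By \eqref{low} the contribution of the upper limit has the right sign, so
$$\int_{s_0}^S\cN\,ds\le C(\cN+\cR)(s_0)+C\int_{s_0}^S\cR\,ds .$$
Averaging in $s_0$ and using \eqref{int} completes the induction.

The collars and the constants depend on $k$, but only on a fixed number of derivatives of $(g,q,b)$. Higher derivatives enter linearly, through the Leibniz rule, as in \eqref{int}. The usual interpolation inequalities and the Sobolev embedding now give the stated estimate.
\end{proof}

\subsection{Ordinary differential equations}

With the Euclidean metric and $\iota=1$, the system $E_1=0$, $E_2=0$ has the solution $q=-2$, $b=\jr^2-2\sigma$. We call it the \emph{straight tube}. For it
$$h=-2,\qquad V=2,\qquad |Z|=2/\jr,\qquad Z-\lambda\alpha=-2\,d\theta .$$
For a large $R$ and $c=(c_1,c_2)$ we choose
$$F=(c_1+r^2)^{-9/4}F_0(r/R),\qquad F_0(\varrho)=\exp\big(1-c_2\varrho^2-(1-\varrho^2)^{-2}\big),$$
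so that
$$\frac1\sigma=\frac{9}{4(c_1+r^2)}+\frac{c_2+2(1-r^2/R^2)^{-3}}{R^2}.$$
If $0<c_1\le1$ and $c_2\ge0$, then $\sigma\le\frac49\jr^2$. So $b\ge\frac19\jr^2$, and the left side of \eqref{pos} is at least $\frac29$. Define
$$T_0=\int_0^RF(2-r^2)r\,dr,\qquad T_1=\int_0^RFr^3dr,\qquad T_2=\int_0^1\varrho^{1/2}F_0\,\omega(2-\omega)\,d\varrho,$$
where $\omega(\varrho)=\varrho^{1/2}F_0(\varrho)^{-1}\int_\varrho^1F_0\varrho^{-3/2}d\varrho$. As $R\to\infty$,
\begin{equation}\label{lim}
T_0\to\tfrac45c_1^{-5/4}(1-2c_1),\qquad T_1\to\tfrac85c_1^{-1/4}.
\end{equation}
For $c_2\ge0$ the function $F_0$ decreases, so $0<\omega<2$ and $T_2>0$. Also $T_2\to0$ as $c_2\to\infty$. Fix $c_2^*>0$ at which $dT_2/dc_2\ne0$, and put $c^*=(\frac12,c_2^*)$. Below, $c$ is close to $c^*$, and constants do not depend on $R$.

On the straight tube, $W$ splits into the modes
$$\eta=r\psi(r)\cos(m\theta+kz),\qquad \chi=\chi_0(r)\sin(m\theta+kz),\qquad m\ge0 .$$
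Its integrand is $F(|B|^2+4\eta\,d\theta(B))-F'\eta^2$, with $B=D\eta\,\dd_s+(\chi_z-\eta')\Theta-(\chi_\theta+\eta')\dd_z$. Let $(m,k)\ne(0,0)$ and $\Lambda=m^2+k^2r^2$. Integrating the last term by parts and minimizing pointwise over $\chi_0$, we get, up to a positive constant factor,
\begin{align}
W_{m,k}&=\int_0^R\Big[\frac{((m+k)r\psi_r+(k-m)\psi)^2}{\Lambda}+((m+k)^2-2)\psi^2+2r\psi\psi_r\Big]Fr\,dr\label{N1}\\
&=\int_0^R\Big[(m+k)^2\big(r^2\psi_r^2+(\Lambda-1)\psi^2\big)+2k^2r^2\Big(\frac b\sigma+\frac{k^2-m^2}{\Lambda}\Big)\psi^2\Big]\frac{Fr\,dr}{\Lambda}.\label{N2}
\end{align}
If $\cL_1=0$, then $\chi_0$ is this minimizer.

We need estimates, uniform in $R$, for the operator corresponding to $k=0$:
$$\mathcal D_m\eta=\sigma\Big(\eta_{rr}+\frac{\eta_r}r-\frac{m^2\eta}{r^2}\Big)-2r\eta_r+2\eta=\frac{\sigma}{Fr^2}\big[(Fr^3\psi_r)_r-(m^2-1)Fr\psi\big],$$
where now $\eta=r\psi$. Put
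$$t=\log r,\qquad \hs=\sigma/\jr^2,\qquad w_m=R^{-1}\sqrt{r\jr}\;e^{-|m|(1-r/(2R))}.$$
Note that $\hs\asymp(1-r/R)^3$, $|\hs_t|\le C\hs^{2/3}$ and $|\hs_{tt}|\le C\hs^{1/3}$. Fix a cutoff $\zeta_0(r)$ equal to $1$ for $r\le1$ and to $0$ for $r\ge2$.

\begin{lemma}\label{ode}
Let $c=c^*$, and let $f$ be continuous on $(0,R)$ with $|f|\le w_m$. For $m\ge3$ the equation $\mathcal D_m(r^2\phi)=\jr^2f$ has a unique solution with
$$(m+\hs m^2)|\phi|+(1+\hs m)|\phi_t|+\hs|\phi_{tt}|\le Cw_m ,$$
and $C$ does not depend on $m$. The same holds for $m=1$ if $\mu r$ is added to the right side of the equation, and for $m=2$ if $\phi$ is replaced in the equation by $\phi+\gamma\zeta_0$. The constants $\mu,\gamma$ are unique and are $O(1/R)$.
\end{lemma}

\begin{proof}
Let $m=1$. Then $Fr^3\psi_r=\int_0^r(\jr^2f+\mu r)Fr^2/\sigma\,dr$ must vanish at $r=R$. This determines $\mu=O(1/R)$. For $r\le1$ we get $|\psi_r|\le Cr^{1/2}/R$. For $r\ge1$ we integrate from $R$ instead and use
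$$\int_r^RFr^5/\sigma\,dr=\tfrac12Fr^4+2\int_r^RFr^3dr\le CFr^4$$
to get $|\psi_r|\le Cr/R$. Together with $\psi(0)=0$, this settles the case $m=1$.

For $m\ge2$, uniqueness follows on multiplying $(Fr^3\psi_r)_r=(m^2-1)Fr\psi$ by $\psi$ and integrating. The equation for $\psi$ obeys the maximum principle. So if $\eta_+>0$ and $-\mathcal D_m\eta_+\ge\jr^2w_m$, then Dirichlet problems on intervals exhausting $(0,R)$ yield a solution with $|\eta|\le\eta_+$.

For large $m$ take $\eta_+=Cr^2w_m/(m+\hs m^2)$. Then $(\log\eta_+)_t=mr/(2R)+O(m^{1/3})$ and $(\log\eta_+)_{tt}=O(m)$. Hence
$$-\mathcal D_m\eta_+\ge r^{-2}\eta_+\big(\tfrac12\sigma m^2+mr^3/R-O(m^{1/3}r^2)\big)\ge\jr^2w_m .$$
For the finitely many other $m$ take $\eta_+=C(r^3+C'r^{3/2})/R$. This works because
$$-\mathcal D_mr^3\ge r(4r^2-5\sigma)\ge\tfrac19r(16r^2-10),\qquad -\mathcal D_mr^{3/2}\ge r^{-1/2}\big(\tfrac74\sigma+r^2\big).$$
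In this case, for $r\le1$ we have $|\eta|+|r\eta_r|\le Cr^{3/2}/R$, so $\eta_{rr}+\eta_r/r-m^2\eta/r^2=O(r^{1/2}/R)$. Variation of constants gives $\eta=\gamma r^m+O(r^{5/2}/R)$ with $\gamma=O(1/R)$. This proves the bound for $\phi$ itself.

The equation now reads $\hs\phi_{tt}-(2r^2\jr^{-2}-4\hs)\phi_t=O(w_m)$. Where $\hs m$ is bounded below, interpolation on $t$-intervals of length comparable to $1/m$ bounds the derivatives. Where $\hs m$ is small, write the equation as $(Fr^4\phi_t)_t=O(Fr^4w_m/\hs)$. Since $\phi$ is bounded, $F\phi_t\to0$ at $r=R$. Also $(\log Fr^4w_m)_t\le-1/\hs$ there. Integration from $R$ gives $|\phi_t|\le Cw_m$, and then $\hs|\phi_{tt}|\le Cw_m$.
\end{proof}

\subsection{Helical solutions}

Let $\Gamma(z)$ be a helix with curvature $\kappa$, torsion $\tau$ and Frenet frame $\mathbf t,\mathbf n,\mathbf b$. For $\tau\ne0$ we take
\begin{equation}\label{helix}
\Gamma=\Big(-\frac{\kappa}{\varpi^2}\cos\varpi z,\ -\frac{\kappa}{\varpi^2}\sin\varpi z,\ \frac{\tau z}{\varpi}\Big),\qquad \varpi=\tau\sqrt{1+\kappa^2/\tau^2},
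\end{equation}
with $\mathbf n=(\cos\varpi z,\sin\varpi z,0)$. In the coordinates $Y=\Gamma(z)+x_1\mathbf n+x_2\mathbf b$ the Euclidean metric is
$$A^2dz^2+|dx+\tau x^\perp dz|^2,\qquad A=1-\kappa x_1,\quad x^\perp=(-x_2,x_1).$$
Put $\iota=1-\tau$. We look for a map $x=X(y)$, independent of $z$, such that the pulled back metric satisfies
\begin{equation}\label{Emu}
E_1=0,\qquad E_2=\mu X_1
\end{equation}
for some $q$, $b(s)$ and a constant $\mu$. For $\kappa=0$ the map $X=y$ gives the straight tube in a rotating frame.

For the moment let $\rho,\theta$ be the polar coordinates of $x$, and describe the level sets of $s$ as graphs $\rho=\rho(s,\theta)$. Put $K=A^2+\tau^2\rho^2$ and $K_0=1+\tau^2r^2$. The unknown is a function $\phi(r,\theta)$, even in $\theta$ and with $P\phi=0$, which defines $\rho$ by
$$\int_0^\rho\frac{A\rho}{K}\,d\rho=\int_0^r\frac{r\,dr}{K_0}+r^2\phi .$$
The volume density $J=A\rho\rho'$ in the coordinates $s,\theta,z$ satisfies $J/K=1/K_0+2\phi+\phi_t$. Set
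$$v_z=K_0\big(1+\iota\tau P(\rho^2/K)\big),\qquad \varphi_\theta=(v_zJ-\iota\tau\rho^2)/K,\qquad \varphi|_{\theta=0}=0 .$$
Then $P\varphi_\theta=1$, so $\varphi$ is an angle. We define $X$ by $X(re^{i\varphi})=\rho e^{i\theta}$. The corresponding field is $v=(\varphi_\theta\dd_z+\iota\dd_\theta)/J$. With $I=\rho_\theta^2+\rho^2A^2/K$, we find $v^\flat=v_sds+v_\theta d\theta+v_zdz$, where
$$v_s=\frac{\iota\rho_\theta}{A\rho},\qquad v_\theta=\frac{\tau v_z\rho^2}K+\frac{\iota I}J,\qquad |v|^2=\frac{v_z^2}K+\frac{\iota^2I}{J^2}.$$
Since $v_z$ depends only on $s$, we have $E_1=0$ with $Jq=\iota(\dd_\theta v_s-v_\theta')-\varphi_\theta v_z'$. As $b$ is free, \eqref{Emu} reduces to
\begin{equation}\label{hod}
(1-P)\big(|v|^2+\sigma q-\mu x_1\big)=0 .
\end{equation}

\begin{lemma}\label{exist}
There is $\delta>0$ such that, for large $R$ and complex parameters with $|\kappa|,|\tau|<\delta/R$ and $|c-c^*|<\delta$, equation \eqref{hod} has a solution with
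$$|\mu|\le C|\kappa|,\qquad |\phi|+|\dd\phi|+|\hs\,\dd^2\phi|\le C|\kappa|\jr\quad\text{for }|\operatorname{Im}\theta|\le\tfrac12,$$
where $\dd=(\dd_t,\dd_\theta)$. It is holomorphic in the parameters, real when they are real, and invariant under $(\kappa,\mu,\theta)\mapsto(-\kappa,-\mu,\theta+\pi)$.
\end{lemma}

\begin{proof}
Let $\cA$ be the space of series $\sum f_m(r)e^{im\theta}$ with continuous coefficients and norm $\sum\sup|f_m|/w_m$. Omitting the factor $R^{-1}\sqrt{r\jr}$ from $w_m$ gives a Banach algebra $\cA_0$, in which $\cA$ is an ideal. The functions $\kappa re^{\pm i\theta}$ have norm $O(\kappa R)$ in $\cA$. We look for a solution
$$\phi=\phi_1+\zeta_0\phi_\gamma,\qquad 1+2\phi_\gamma=(\cosh2\gamma-\sinh2\gamma\cos2\theta)^{-1},$$
noting that $P\phi_\gamma=0$. The norm of the unknown $(\phi_1,\gamma,\mu)$ is $R|\gamma|+R|\mu|$ plus the $\cA$-norms of $\phi_1$, $\dd\phi_1$ and $\hs\,\dd^2\phi_1$.

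By the formulas above, $(|v|^2+\sigma q)/\jr^2$ is built from bounded radial factors, averages, and holomorphic functions of $\phi$, $\dd\phi$, $\hs\,\dd^2\phi$, $\kappa re^{\pm i\theta}$, $\tau r$ and $\tau$. Here we use that $q$ is affine in $\dd^2\phi$, and that $\tau v_z$, $v_z/\jr$, $v_z'/\tau$ and $\tau\varphi_\theta$ are of this form. So the left side of \eqref{hod}, divided by $\jr^2$, is a bounded holomorphic map into $\cA_0$. It is defined on a ball of fixed radius in the unknowns and in $(\kappa R,\tau R,c-c^*)$.

This map is also bounded into $\cA$. As $\cA$ is an ideal, it is enough to check this for $\phi_1=0$ and $\kappa=\mu=0$. Then the expression is smooth in $r\ge0$ and vanishes if $r\ge2$ or $\gamma=0$. It also vanishes at $r=0$. Indeed, in that limit $s$ is a quadratic form in $x$, $|v|^2=1$, and $q=-v_z'-2\iota\tau-\iota^2\Delta_xs$ does not depend on $\theta$. So the expression is $O(\gamma r)$, as required.

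The map vanishes when the unknowns and $\kappa$ are zero. At the centre of the ball, its derivative in the unknowns is the operator of Lemma \ref{ode}, whose inverse is bounded uniformly in $R$. Cauchy's estimates and the contraction principle give a locally unique solution for a fixed $\delta$. The factor $|\kappa|$ comes from the Schwarz lemma, and the symmetries come from uniqueness.
\end{proof}

\begin{lemma}\label{smooth}
Let in addition $|\tau|\le R^{-4/3}$ and $|\kappa|\le R^{-15/8}$. Then $X$ is smooth on the closed disc and depends holomorphically on the parameters in every $C^j$. For each $j$, $\jr^{j-1}\nabla^j(X-y)\to0$ uniformly as $R\to\infty$. For real parameters and large $R$, we have $b>0$ and \eqref{pos} holds.
\end{lemma}

\begin{proof}
Fix $r_0>0$. For $r\ge r_0$ we can solve \eqref{hod} for the highest derivative:
$$\hs\phi_{tt}=\Psi(t,\phi_t,\phi,\phi_\theta,\hs\phi_{t\theta},\hs\phi_{\theta\theta}).$$
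Here $\hs$ is taken at $c^*$, and the values are bounded holomorphic functions on a strip in $\theta$, which we shrink at each step. All derivatives of $\Psi$ are bounded, and $\dd\Psi/\dd\phi_t$ is close to $2$ near $r=R$.

Suppose that $\dd_t^i\phi$ for $i\le j$ and $\hs\,\dd_t^{j+1}\phi$ are bounded, as they are for $j=1$. Then $w=\dd_t^{j+1}\phi$ satisfies
$$\hs w_t=(\dd\Psi/\dd\phi_t-j\hs_t)w+O(1).$$
If the norm of $w$ exceeded a certain constant at a point with $r/R$ close to $1$, it would grow at least like $\exp\int dt/\hs$. This contradicts the bound for $\hs w$. So $w$ and $\hs w_t$ are bounded. Thus all derivatives of $\phi$ in $t,\theta$ are bounded for $r\ge r_0$, and by the Schwarz lemma they are $O(\kappa R)$. Hence all derivatives of $\varphi-\theta$ are $O\big((1+|\tau|R^2)\kappa R\big)=o(1)$. This proves the claims about $X$ for $r\ge r_0$.

Near the axis we return to the coordinates $y$ and write $X=y+\xi$, with $\Theta$ acting on Cartesian components. By Lemma \ref{exist}, $\Sigma=(\nabla\xi,\nabla\Theta\xi)$ is uniformly small for $r\le1$. With $\Xi=\iota\Theta X+\tau X^\perp$ we have
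$$J=A\det\nabla X=(A^2+\tau\,\Xi\cdot X^\perp)/v_z,\qquad |v|^2=(A^2+\Xi\cdot\Xi)/J^2,$$
$$Jq=-\iota\lambda_0-v_z',\qquad \lambda_0\,dy_1\wedge dy_2=\sum\nolimits_i d(\Xi_i/J)\wedge dX_i .$$
By Stokes' formula, $v_z$ and $v_z'$ are averages of analytic functions of $y,X,\nabla X$; they equal $1$ and $0$ when $\tau=0$. Use the second expression for $J$ in $|v|^2$, $q$ and $\lambda_0$. For $\kappa=\tau=0$ the linear parts of $\det\nabla X$ and $\lambda_0$ are $\ddiv\xi$ and $\Theta\curl\xi+2\ddiv\xi$. Moreover $P\curl\xi=0$ by symmetry. So the identity for $J$, its $\Theta$-derivative and \eqref{Emu} express the divergence and the curl of both $\xi$ and $\Theta\xi$ in the form $\Phi(y,\xi,\Sigma)$. Here $\Phi$ is built from analytic functions and the operators $P$, $\Theta^{-1}$, and on a small disc its derivative in $\Sigma$ is small.

Cutting $\xi$ off adds only smooth terms, by the first part of the proof. We get $\Sigma=\mathcal C\big(\zeta\,\Phi(y,\xi,\Sigma)+\text{smooth}\big)$, with a cutoff $\zeta$ and a Calder\'on--Zygmund convolution operator $\mathcal C$. For any rotation invariant seminorm, $P$ and $\Theta^{-1}$ are bounded with respect to $\sup_{|e|=\epsilon}\|\Sigma(\cdot+e)-\Sigma\|/\epsilon$. So this quantity can be absorbed, and it is bounded independently of $\epsilon$. Use first the $L^4$ norm, which gives $\Sigma\in C^{1/2}$. Then use the $C^{1/2}$ seminorm of the derivatives of order $0,1,2,\dots$ in turn, treating lower terms by interpolation. The smallness needed is the same at every order. So $\xi$ is bounded in every $C^j$ near the axis. It is small and holomorphic in the parameters in $C^0$, hence also in every $C^j$.

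Finally, the displayed formulas show that $J-1$, $\lambda_0-2$, $q+2$ and $|v|^2/\jr^2-1$ tend to zero together with all derivatives $\jr^j\nabla^j$. Since $\hs$ and $\sigma'$ are bounded, $b/\jr^2$ and the left side of \eqref{pos} differ by $o(1)$ from their values for the straight tube.
\end{proof}

Let $\cT=\int_{z=0}\big(p+(u\cdot\mathbf t)^2\big)dx$ be the tangential force across a section, with $u,p$ as in Lemma \ref{euler}. Put
$$\tau_*=\tfrac{16}5\,2^{1/4}/T_2(c_2^*),\qquad \tau_0=\tau_*R^{-3/2},\qquad \iota_0=(1-\tau_0)/\tau_0 .$$
For $|\kappa|\le R^{-15/8}$ define $\tau(\kappa)=\tau_0(1+o(1))$ by $(1-\tau)/\varpi=\iota_0$. With $L=2\pi/\varpi$, the rotation number of $D$ is then $\iota_0$ for every $\kappa$.

\begin{lemma}\label{force}
For large $R$, real $|\kappa|\le R^{-15/8}$ and $\tau=\tau(\kappa)$, the equations $\cT=0$, $\mu/\kappa=0$ have a unique solution $c$ near $c^*$. It is real, nondegenerate, and analytic in $\kappa$ and $R$.
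\end{lemma}

\begin{proof}
On the domain of Lemma \ref{exist}, the functions $\cT$ and $\mu/\kappa$ are holomorphic, even in $\kappa$ and uniformly bounded; the integrand of $\cT$ is $O(\jr^{-5/2})$. For the straight tube $p_r=Fr$, so $\cT=\pi T_0$. Hence
$$\cT=\pi T_0+O(\kappa^2R^2),\qquad \mu/\kappa=\mu_1(\tau)+O(\kappa^2R^2),$$
where $\mu_1=\dd_\kappa\mu|_{\kappa=0}$. Both errors are $o(\tau_0)$.

We compute $\mu_1$ for any real $\tau=O(R^{-3/2})$, $\tau\ne0$. Place the helices as in \eqref{helix} and differentiate \eqref{Emu} in $\kappa$ at $\kappa=0$. The displacement is the sum of $-\tau^{-2}\mathbf n$, of $\dd_\kappa X$, and of a vector along the axis. It becomes horizontal after subtracting a multiple of $D$, which affects neither $a$ nor $\eta$. Multiply it by $-\tau^2$. By Lemma \ref{lin}, its mode $m=1$, $k=-\tau$ has a profile $\psi_*=1+k^2\psi_1$ with
\begin{equation}\label{star}
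W_{1,k}(\psi_*,\tilde\psi)=k^2\mu_1\int_0^R\frac{Fr^3}\sigma\,\tilde\psi\,dr .
\end{equation}
By Lemma \ref{exist}, $\psi_1(0)=0$ and $|\psi_1|+|r\dd_r\psi_1|\le C\jr^2$. Identity \eqref{star} extends to complex $c$ by analyticity. By \eqref{N1},
$$W_{1,k}(\psi,\tilde\psi)=\int_0^R\big[(1+k)^2r^2\psi_r\tilde\psi_r+k^2\jr^2r(\psi\tilde\psi)_r+k^2(2-r^2+2kr^2+k^2r^2)\psi\tilde\psi\big]\frac{Fr\,dr}{K_0}.$$
Let $\tilde\psi$ approach the indicator function of $(r,R)$, where $\varrho=r/R\in(0,1)$ is fixed. We get
$$Fr^3\dd_r\psi_1+Fr^4-\int_r^RFr^3dr=o(R^{-1/2}),$$
that is, $\dd_r\psi_1=r(\omega(\varrho)-1+o(1))$. Next take $\tilde\psi=1$. As $\int Fr^3/\sigma\,dr=\int Fr\,dr$, this gives
$$\mu_1\int_0^RFr\,dr=T_0+2kT_1+k^2\int_0^R(r\dd_r\psi_1-\psi_1+r^2)Fr^3dr+o(k^2R^{3/2}).$$
Integrate the term with $\psi_1$ by parts and use dominated convergence. Since $(\omega-1)-\omega(\omega-1)+1=\omega(2-\omega)$, we obtain, uniformly in $c$,
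\begin{equation}\label{rod}
\mu_1(\tau)\int_0^RFr\,dr=T_0-2\tau T_1+\tau^2R^{3/2}\big(T_2+o(1)\big).
\end{equation}

By \eqref{lim} and \eqref{rod}, the holomorphic functions $\cT/\pi$ and $\tau^{-1}\big(\kappa^{-1}\mu\int Fr\,dr-\cT/\pi\big)$ of $c$ converge uniformly to
$$\tfrac45c_1^{-5/4}(1-2c_1)\qquad\text{and}\qquad\tau_*T_2(c_2)-\tfrac{16}5c_1^{-1/4}.$$
This pair has a nondegenerate zero at $c^*$, which therefore persists. In the variable $r/R$, equation \eqref{hod} depends analytically on $R$. So the analytic dependence follows from the implicit function theorem.
\end{proof}

Consider the form $W$ at the solution given by Lemma \ref{force}, with $L=2\pi/\varpi$. Let $Y_1$ be the first Cartesian coordinate, regarded as a function on $M$, and put
$$l_1(U)=\int FJX_1\eta/\sigma,\qquad l_2(U)=\int FJY_1\eta/\sigma .$$

\begin{lemma}\label{nondeg}
For every large $R$ outside a countable set there is $\epsilon_0>0$ such that the form $W+\epsilon_0(l_1^2+l_2^2)$ is invertible on $\cH$ for all but finitely many $\kappa\in[0,\frac12R^{-15/8}]$.
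\end{lemma}

\begin{proof}
We first find the kernel of $W$ for $\kappa=0$. Its elements are smooth by Lemma \ref{reg}, and it splits into modes $(m,k)$ with $k=-j\tau_0$, $j\in\mathbb Z$. On the mode $(0,0)$ the form is positive, because \eqref{hel} vanishes. For $|k|\ge m$, $k\neq0$, it is positive by \eqref{N2}. For $k=0$, $m\ge1$, the same formula leaves only the translation $m=1$, $\psi=1$.

Fix any other pair $(m,j)$ and let $R\to\infty$. The mode is invariant under the screw motion with torsion $\tau=j\tau_0/m$. So an element of the kernel gives a solution $r^2\phi=\eta/K_0$ of equation \eqref{hod} linearized at $\kappa=0$, with this $\tau$. The linearization in $(\phi_1,\gamma,\mu)$ is invertible by the proof of Lemma \ref{exist}. For $m\ge2$ this gives $\eta=0$, and then $\xi=0$. For $m=1$, apply it to $\psi-\psi(0)\psi_*$. We find that the kernel is trivial unless $\mu_1(j\tau_0)=0$, in which case it is spanned by $\psi_*$. This is the case for $j=1$ and all large $R$. For $j\ne0,1$, formula \eqref{rod} with $T_0=0$ gives
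$$\mu_1(j\tau_0)\int_0^R Fr\,dr=2\tau_0T_1\big(j^2-j+o(1)\big)\ne0 .$$

On the ray of those $R$ for which $|j|\tau_0<m$ we have $m+k\ne0$. So on this mode the squared norm of $\cH$ is equivalent to $\int F(|\xi|^2+|\ddiv\xi|^2+\eta^2/\sigma)$. After rescaling $y$ and $z$, we have an analytic family of Fredholm forms on a fixed space. If $(m,j)\ne(1,1)$, it is invertible for large $R$, hence outside a discrete subset of the ray. We discard these subsets for all $(m,j)$.

The kernel is now spanned by the modes $(1,-\tau_0)$ and $(1,0)$, with the positive profiles $\psi_*$ and $1$. On it $l_1$ and $l_2$ are independent, because $X_1=r\cos(\theta-\tau_0z)$ and $Y_1=r\cos\theta$ in the coordinates of the straight tube. So $W+\epsilon_0(l_1^2+l_2^2)$ is invertible at $\kappa=0$ for small $\epsilon_0>0$. In the variable $\varpi z$ the space $\cH$ does not depend on $\kappa$, as $\iota_0$ is fixed. By Lemmas \ref{reg}, \ref{smooth} and \ref{force} we again have an analytic family of Fredholm forms, and the claim follows.
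\end{proof}

\section{The flow}

Fix $n$. Take a large $R$ as in Lemma \ref{nondeg}, with $\iota_0$ irrational. Then take a nonexceptional $\kappa$ for which the radius $\kappa/\varpi^2$ of the helix lies between $2nR$ and $3nR$. This is possible because it requires $\kappa\asymp nR^{-2}$, which is much less than $R^{-15/8}$. From now on $R,\kappa,\tau$ are fixed. For $c$ near the value given by Lemma \ref{force}, let $F,\sigma,b$ be those of the helical solution with parameter $c$.

The map $Y\mapsto\big((\varepsilon^{-1}+Y_1)e^{i\varepsilon Y_3},Y_2\big)\in\mathbb C\times\Rs$ bends the axis of the helix into a circle. It pulls the Euclidean metric back to
\begin{equation}\label{bent}
dY_1^2+dY_2^2+(1+\varepsilon Y_1)^2dY_3^2 ,
\end{equation}
which makes sense also for $\varepsilon=0$. Consider maps $X:M\to\Rs^2$, now depending on $z$, with $X_1$ even and $X_2$ odd in $(\theta,z)$. Let $g$ be the pullback of \eqref{bent} by $Y=\Gamma+X_1\mathbf n+X_2\mathbf b$. It is a symmetric metric on $M$. Define
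$$\cF(X,q,c,\nu;\varepsilon)=\big(E_1,\ E_2-\nu Y_1,\ \cI\big),\qquad \cI=\int\frac{p+u_3^2}{1+\varepsilon Y_1}\,J .$$
Here $\nu\in\Rs$, and $u_3$ is the component of $u$ along the unit vector $e_3$ in the direction of $Y_3$.

We first evaluate $\cI$ on the helical solutions, with $\varepsilon=0$ and variable $c$. By Lemma \ref{euler}, for any periodic field $\cV$,
$$\int\big(u\cdot\nabla_u\cV+p\ddiv\cV\big)J=O(\mu).$$
The force $\mathbf f=\int(p\mathbf t+(u\cdot\mathbf t)u)\,dx$ across a section has constant components in the Frenet frame. The choice $\cV=\mathbf n(z)$ gives $\tau\,\mathbf f\cdot\mathbf b=\kappa\cT+O(\mu)$. The choice $\cV=(Y_3-\tau z/\varpi)e_3$ gives $\cI=(\tau L/\varpi)\,\mathbf f\cdot e_3+O(\mu)$. Since $e_3=(\tau\mathbf t+\kappa\mathbf b)/\varpi$, we get $\cI=L\cT+O(\mu)$. So the solution of Lemma \ref{force}, with $\nu=\varepsilon=0$, is a zero of $\cF$, and the map $c\mapsto(\mu,\cI)$ has an invertible differential there. We call this zero the base point.

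We use the following form of the Nash--Moser theorem \cite[III, Theorem 3.3.1]{H}. \emph{Let $\cF(x;\varepsilon)$ be a smooth tame map of tame spaces with $\cF(x_0;0)=0$. Suppose that near $(x_0;0)$ there is a smooth tame family of linear maps $\mathcal K$ such that $D_x\cF\,\mathcal KG-G$ is a smooth tame expression bilinear in $\cF$ and $G$. Then for small $\varepsilon$ the equation $\cF=0$ has a solution $x(\varepsilon)$, smooth in $\varepsilon$, with $x(0)=x_0$.}

Every variation of $X$ has the form $dX(\xi)$ with a horizontal $\xi$, and then $\delta g=\Lie_\xi g$. By Lemma \ref{lin}, up to an error bilinear in $\cF$ and $\xi$, the derivative of $\cF$ is an operator $\widehat\cL(\xi,\dot q,\delta c,\delta\nu)$ whose first two components equal $\cL(\xi,\dot q)$ when $\delta c=0$ and $\delta\nu=0$. We need a right inverse of $\widehat\cL$.

Freeze the functions $X_1,Y_1$ in $l_1,l_2$ at the base point. Let $\mathcal Y$ be the span of the corresponding vectors $(0,X_1,0)$, $(0,Y_1,0)$ and of $(0,0,1)$. The form of Lemma \ref{nondeg} stays invertible near the base point, and \eqref{pos} persists. By Lemma \ref{reg}, the operator $\cL-\epsilon_0(0,X_1l_1+Y_1l_2)$ has a tame family of inverses. This family is continuous by the resolvent identity, hence smooth tame \cite[II, Theorem 3.1.1]{H}. It is a right inverse of $\widehat\cL$ modulo $\mathcal Y$.

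At the base point, $\mathcal Y$ is spanned by the images under $\widehat\cL$ of three vectors. The variation of $\nu$ gives $(0,-Y_1,0)$, and the variations of $c$ along the helical family give $(0,\delta\mu\,X_1,\delta\cI)$. At nearby points, correct these three vectors with the inverse just constructed, so that their images lie in $\mathcal Y$. By continuity the images still form a basis of $\mathcal Y$. This gives a smooth tame right inverse of $\widehat\cL$. Hence $\cF=0$ has a smooth solution for every small $\varepsilon$.

For this solution $\nu=0$. Indeed, in the metric \eqref{bent} the field $\cV=\dd/\dd Y_1$ has $\nabla\cV=\varepsilon(1+\varepsilon Y_1)^{-1}e_3\otimes e_3$. Lemma \ref{euler} gives $\nabla_uu+\nabla p=-\frac12\nu Y_1\nabla F$. Multiplying by $\cV$ and integrating, we get
$$\frac\nu2\int F\ddiv(Y_1\cV)\,J=-\varepsilon\cI=0,$$
and the integral on the left is positive. So $(u,p)$ is an Euler flow.

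It remains to close the tube. Lift $Y$ to $\{|y|\le R\}\times\Rs$. The map $X$ is $C^1$ close to $y$, and $\kappa R$ and $\kappa/\tau$ are small. So $Y$ is an embedding, and each plane $Y_3=\text{const}$ meets its image within distance $2R$ of the point of the helix in that plane. The pitch of the helix is $\tau L/\varpi$. For large $N$ coprime to $n$, choose $\varepsilon$ so that
$$N\,\tau L/\varpi=2\pi n/\varepsilon .$$
The bending map identifies $Y_3$ modulo $2\pi/\varepsilon$. A shift by $2\pi j/\varepsilon$, $0<j<n$, turns the point of the helix through the angle $2\pi jN/n\notin2\pi\mathbb Z$. So it moves this point by at least $4nR\sin(\pi/n)\ge8R$, and the shifted tubes are disjoint. Therefore $N$ periods of the tube form an embedded solid torus in $\Rs^3$. Its core is $C^1$ close to the image of the helix, which is the standard $(n,N)$ torus knot.

Extend $u$ and $p$ by zero. They are smooth because $\sqrt F$ is flat at the boundary, and $u\ne0$ inside. This proves (i). The support lies within $5nR$ of a circle of radius $1/\varepsilon$, so dilation by $\varepsilon$ gives (ii). Property (iii) holds because $\cB'=-bF/\sigma<0$ and $\iota_0$ is irrational.

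Finally, the isometries preserving $u$ form a compact Lie group, and they preserve the core. If the group were infinite, it would contain all rotations about an axis, and the core would be a circle. But before the dilation the curvature and the torsion of the core tend to $\kappa\ne0$ and $\tau\ne0$ as $\varepsilon\to0$. This proves (iv) and completes the proof of the Theorem.

\section{Other knots}

One would like to know whether every knot type occurs as the support of a smooth steady flow. We have neither proved nor disproved this. The number $N_0$ is not estimated, so the Theorem does not cover the trefoil, for example.

The method of \cite{EPP} does not apply directly. There it is enough to separate the sheets of a multiply covered axis by an arbitrarily small amount, since the flow can then be restricted to a thinner tube. A compactly supported flow cannot be restricted, so the sheets have to move apart by more than the thickness of the tube.

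The following interpretation is only heuristic. Formula \eqref{rod} resembles the equilibrium condition for a twisted elastic rod, in which $T_0$, $T_1$ and $R^{3/2}T_2$ play the roles of tension, torque and bending stiffness. The torque cannot vanish when the rotation number is constant and nonzero. A rod under no force then coils with a wavelength proportional to the ratio of stiffness to torque. The slow decay $F\sim r^{-9/2}$ keeps the torque bounded and makes this wavelength much larger than the thickness, which is what leaves room for the $n$ strands. The same picture suggests that the remaining torus knots can be realized, while general knots will need a further mechanism.

\end{document}
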